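\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Operator-valued spectral measures and a multidimensional Deift--Killip theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\ge2$ and let $V(x,y)$, $x\in\R$, $y\in\R^{d-1}$, be a bounded random potential whose law is invariant under integer translations in $y$. Assume that
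\[\mathbb E\int_{\R\times[0,1)^{d-1}}V(x,y)^2\,dx\,dy<\infty .\]
We prove that, almost surely, $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity at almost every positive energy. No smallness, smoothness, independence or oscillation is required. The same holds on $\Z^2$ throughout the free spectrum. The proof bounds the reverse Kullback information of the operator-valued spectral measure, which is the rate function of Gamboa and Rouault, by the $L^2$ norm of the potential. The main step is such a bound for $p$ coupled channels with arbitrary thresholds, with a constant that depends neither on $p$ nor on the thresholds.
\end{abstract}

\section{Introduction}
\subsection{From random spectral measures to sum rules}
Gamboa and Rouault \cite{GR} showed that the spectral measure of a Haar unitary matrix, relative to a fixed subspace of dimension $p$, obeys a large deviation principle. Its rate function is the Szeg\H o integral $-\int\log\det\mu'$. Taking all $p$ together, they obtained a rate function on operator-valued measures. The Szeg\H o integral is also a sum over recursion coefficients, and this double expression led to the probabilistic approach to sum rules \cite{GNR1,GNR2}.

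Sum rules matter in spectral theory because a finite Szeg\H o integral forces the density of $\mu$ to be positive almost everywhere. This mechanism underlies the theorem of Deift and Killip \cite{DK}: a potential in $L^2(\R)$ preserves the absolutely continuous (a.c.) spectrum. Killip and Simon \cite{KS} gave it a definitive form for Jacobi matrices. Their theorem was extended to matrix measures in \cite{DKS}, and recently to Hilbert--Schmidt perturbations in infinite dimension by Missaoui \cite{Mi}.

A Schr\"odinger operator on $\R^d$ is a one-dimensional operator with operator coefficients, so it is a natural target for this theory. The results just quoted do not reach it, for two reasons. The potential is not a Hilbert--Schmidt perturbation. More seriously, their reference measure is a scalar measure times the identity, whereas the transverse kinetic energy opens the channels at different energies, and these thresholds fill a half-line.

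Simon \cite{Si} conjectured that the a.c.\ spectrum survives in $\R^d$ when the mean of $V^2$ over the sphere of radius $r$ is integrable in $r$. Becker and Yang \cite{BY} have disproved this conjecture. The positive results for slowly decaying potentials use further structure, such as oscillation \cite{De1,LNS} or independent centred values \cite{Bo}. Other results concern potentials supported on a hyperplane \cite{JL}, or independent decaying potentials on strips of finite width \cite{FHS,GS}. In a different direction, the preprint \cite{OA} obtains an interval of a.c.\ spectrum for weak independent uniform disorder on $\Z^d$, $d\geq3$.

\subsection{Content of this paper}
We show that the bare $L^2$ condition suffices in every dimension when spheres are replaced by parallel hyperplanes along which the potential is stationary (Theorem \ref{trandom} and Corollary \ref{cac}). For example, $-\Delta+a(x)q(x,y)$ almost surely has a.c.\ spectrum of infinite multiplicity on $(0,\infty)$, for every $a\in L^2\cap L^\infty$ and every bounded stationary field $q$.

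This follows from a deterministic inequality for $p\times p$ matrix measures which is uniform in $p$ and in the thresholds (Theorem \ref{tcont}). To prove it we study the principal minor of the transmission matrix formed by the channels with threshold at most $\lambda$. These channels decay most slowly at every complex energy, so the minor is controlled by a sum of lowest eigenvalues. For a fixed $\lambda$ the resulting bound deteriorates when the thresholds come close together. After averaging over $\lambda$, the gaps between thresholds disappear from it.

Several ingredients come from earlier work. Principal minors are a basic tool for first order systems \cite{BC}, and Denisov \cite{De2} used them in trace formulas for such systems. The lowest channel alone plays a similar role in \cite{LNS}. Our averaging rests on Koplienko's spectral shift function \cite{Ko,GPS}. Localization in energy by thin triangles is due to Killip \cite{Ki}, and the use of semicontinuity of the entropy follows \cite{KS}.

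Section \ref{spre} contains the definitions and four lemmas. The results are stated in Section \ref{sres}, first in finite dimension and then for random operator-valued measures. Section \ref{sproofs} contains the proofs.

\section{Preliminaries}\label{spre}
\subsection{Notations}
For a matrix $A$ we set $\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/2i$. The operator norm is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_2$, and the trace $\tr$ is not normalized. Projections are orthogonal. If $P$ is a projection, functions and determinants of $PAP$ are computed on $\ran P$. If $\mu$ is an operator-valued measure, $\mu_F$ is its compression to the subspace $F$. Finally,
\[\eta(t)=t-1-\log t\quad(t>0),\qquad \eta(0)=+\infty .\]
This function is convex and nonnegative.

\subsection{Operator-valued spectral measures}\label{sspec}
Let $B\ge0$ be self-adjoint on a Hilbert space $\mathfrak H$, and let $P_\lambda=1_{[0,\lambda]}(B)$. Let $V(x)$ be a measurable family of self-adjoint operators with $\|V(x)\|\le v_0$. In the \emph{continuous case} we consider
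\begin{equation}\label{H}
H=-\partial_x^2+B+V(x)\quad\text{on }L^2(\R,\mathfrak H).
\end{equation}
In the \emph{discrete case}, $x\in\Z$, the operator $\partial_x^2$ is the second difference, and integrals in $x$ are sums. The spectrum of $H$ lies in $\Sigma=[-v_0,\infty)$.

For $\phi\in\mathfrak H$, the distribution $\delta_0\otimes\phi$ belongs to the dual of the form domain of $H$. The \emph{spectral measure} $\mu$ is the operator-valued measure defined by
\begin{equation}\label{mu}
\langle\delta_0\otimes\phi,(H-z)^{-1}\delta_0\otimes\psi\rangle=\int\frac{\langle\phi,d\mu(E)\psi\rangle}{E-z},\qquad z\notin\Sigma .
\end{equation}
The measure $(E+v_0+1)^{-1}d\mu(E)$ is the ordinary spectral measure of the vectors $(H+v_0+1)^{-1/2}\delta_0\otimes\phi$. Hence, for $\dim F<\infty$, the rank of the density $\mu_F'(E)$ is almost everywhere at most the a.c.\ multiplicity of $H$ at $E$. Also, convergence of the transforms (\ref{mu}) at all large negative $z$ implies vague convergence of the measures.

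When $V=0$, the resolvent has kernel $\omega^{-1}e^{-\kappa|x-x'|}$. Here $\kappa$ and $\omega$ are the functions of $B$ and $z$ given by $\gamma:=\Re\kappa>0$ and
\[
\begin{array}{lll}
\kappa^2=B-z,&\omega=2\kappa&\text{(continuous case)},\\
2\cosh\kappa=2+B-z,&\omega=2\sinh\kappa&\text{(discrete case)}.
\end{array}
\]
We denote the free spectral measure by $\mu^0$. On $\ran P_\lambda$, its density at $E>\lambda$ is $\frac1{2\pi}(E-B)^{-1/2}$ in the continuous case. In the discrete case it is $\frac1\pi((E-B)(4-E+B))^{-1/2}$ for $\lambda<E<4$.

\subsection{The rate function}
\begin{defi}
Let $\nu,\nu^0$ be nonnegative matrix measures on a bounded open interval $J$, where $\nu^0$ has a continuous positive definite density $W_0$. Let $W_0^{-1/2}\,d\nu\,W_0^{-1/2}=X\,dE+d\tilde\nu_s$ be the Lebesgue decomposition. We set
\[\I_J(\nu\,|\,\nu^0)=\int_J\tr\eta(X(E))\,dE+\tr\tilde\nu_s(J).\]
\end{defi}
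For a matrix probability measure on the circle and $W_0=I$, the same expression equals $-\int\log\det\nu'$, the rate function of \cite{GR}. If $\I_J(\nu\,|\,\nu^0)<\infty$, then $\nu'$ is invertible almost everywhere on $J$.

\begin{lem}\label{lrate}
\begin{enumerate}
\item If $\nu_n\to\nu$ vaguely on $J$ and the density of $\nu^0_n$ tends uniformly to $W_0$, then $\I_J(\nu\,|\,\nu^0)\le\liminf_n\I_J(\nu_n\,|\,\nu_n^0)$.
\item Let $\Phi_j$ be finitely many injective matrices and $U_j=W_0^{1/2}\Phi_j(\Phi_j^*W_0\Phi_j)^{-1/2}$. Then
\[\sum_j\I_J(\Phi_j^*\nu\Phi_j\,|\,\Phi_j^*\nu^0\Phi_j)\le\sup_{E\in J}\Big\|\sum_jU_jU_j^*\Big\|\ \I_J(\nu\,|\,\nu^0).\]
In particular, compression decreases $\I_J$.
\end{enumerate}
\end{lem}

\subsection{Sums of eigenvalues and subharmonic functions}
The function $\xi$ in the next lemma is Koplienko's spectral shift function.

\begin{lem}\label{lkop}
Let $\Gamma,D$ be Hermitian matrices and $\Pi_t=1_{(-\infty,t]}(\Gamma)$. There is a function $\xi\ge0$ with $\int_\R\xi=\frac12\|D\|_2^2$ such that, for every $t$ and every projection $Q$ of the same rank as $\Pi_t$,
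\[\tr\big[(\Pi_t-Q)(\Gamma+D)\big]\le\xi(t).\]
\end{lem}

In the last two lemmas $u$ is assumed to be bounded above, but the conclusions do not involve this bound.

\begin{lem}\label{ltri}
Let $k\geq1$ and $M\ge0$. Let $u$ be subharmonic and bounded above on $\{b<\Re z<b',\ 0<\Im z<1\}$, with $u(z)\le M(\Im z)^{-k}$. Assume that $\limsup_{z\to E}u(z)\le0$ for all but countably many $E\in(b,b')$. Then $u(z)\le CM$ whenever $\Re z$ lies in the middle half of $(b,b')$, where $C=C(b,b',k)$.
\end{lem}

An \emph{approach to $J$} is a family of continuous maps $z_\varepsilon$ on $\bar J$ such that $z_\varepsilon(E)=E+i\varepsilon h(E)+O(\varepsilon^2)$ uniformly as $\varepsilon\downarrow0$, with $h$ continuous and positive.

\begin{lem}\label{lpot}
Let $\mathbb D$ be a closed disc with real centre and rightmost point $E_1<\inf J$. Let $u$ be subharmonic and bounded above on $\Omega=\C\setminus(\mathbb D\cup[E_1,\infty))$, with $|u(z)|=O(1/|z|)$ at infinity. Assume that, for some $M\geq0$,
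\[\limsup_{z\to w}u(z)\le\frac M{1+|w|}\]
for all but countably many $w\in\partial\Omega$. Then there is an approach to $J$ such that $-\int_Ju(z_\varepsilon(E))\,dE\le CM$, where $C=C(\mathbb D,J)$.
\end{lem}

\section{Szeg\H o inequalities}\label{sres}
Throughout, $\Lambda>0$ and $J$ is a bounded open interval. We assume that $\bar J\subset(\Lambda,\infty)$ in the continuous case and that $\bar J\subset(\Lambda,4)$ in the discrete case.

\subsection{The spectral measure in finite dimension}
Let $\mathfrak H=\C^p$ and $F=\ran P_\Lambda$.

\begin{theo}\label{tcont}
In the continuous case, for every $\sigma\ge0$,
\begin{equation}\label{main}
\I_J(\mu_F\,|\,\mu^0_F)\le C\int_\R\tr\big[(1+B)^{-\sigma}V(x)^2\big]\,dx .
\end{equation}
The constant $C$ depends only on $\Lambda,J,v_0,\sigma$. It depends neither on $p$ nor on $B$.
\end{theo}

\begin{theo}\label{tdisc}
In the discrete case, if $B\le b_0$, then
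\[\I_J(\mu_F\,|\,\mu^0_F)\le C\sum_{x\in\Z}\tr V(x)^2 ,\]
where $C$ depends only on $\Lambda,J,v_0,b_0$.
\end{theo}

\begin{rem}
The exponent $2$ is optimal. Already for $p=1$ there are potentials of size $O(|x|^{-1/2})$ without a.c.\ spectrum \cite{KLS}.
\end{rem}

\subsection{Operator-valued random measures}
Let $m=d-1\ge1$ and let $B=-\Delta_y$ on $\mathfrak H=L^2(\R^m)$ or $\ell^2(\Z^m)$. Let $\tau_j$ be the translation by $j\in\Z^m$. When $V(x)$ is multiplication by a real function $V(x,\cdot)$, the operator (\ref{H}) is $-\Delta+V$ on $\R^d$ or $\Z^d$.

A jointly measurable random potential is called \emph{stationary} if $V(\cdot,\cdot+j)$ has the law of $V$ for all $j\in\Z^m$. We then put
\[\E(V)=\mathbb E\int_{\R\times[0,1)^m}V^2\,dx\,dy,\qquad\text{respectively}\qquad\E(V)=\mathbb E\sum_{x\in\Z}V(x,0)^2 .\]
A finite-dimensional subspace $F\subset\ran P_\Lambda$ is called \emph{admissible} if its elements have smooth Fourier transforms. With $P_F$ the projection on $F$, let
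\[\beta(F)=\sup_{\theta\in\R^m}\Big\|\sum_{j\in\Z^m}e^{ij\cdot\theta}P_F\tau_jP_F\Big\|<\infty .\]

\begin{theo}\label{trandom}
Let $V$ be stationary with $|V|\le v_0$. In both the continuous and the discrete case, every admissible $F$ satisfies
\begin{equation}\label{mainrandom}
\mathbb E\,\I_J(\mu_F\,|\,\mu_F^0)\le C\,\beta(F)\,\E(V),
\end{equation}
where $C$ depends only on $\Lambda,J,v_0,d$.
\end{theo}

\begin{cor}\label{cac}
Let $d\geq2$ and let $V$ be bounded and stationary, with $\E(V)<\infty$. Almost surely, the a.c.\ spectrum of $-\Delta+V$ has infinite multiplicity
\begin{enumerate}
\item at almost every $E>0$, on $\R^d$;
\item at almost every $E\in(0,4)\cup(4d-4,4d)$, on $\Z^d$. For $d=2$ this is almost every point of the free spectrum $[0,8]$.
\end{enumerate}
\end{cor}

\begin{rem}
The number $\beta(F)$ is the norm of $\sum_j\tau_jP_F\tau_j^*$. If $F$ is spanned by orthonormal translates of one function $\phi$, then $\beta(F)\le\beta(\C\phi)\dim F$. Thus (\ref{mainrandom}) bounds the rate function per channel, uniformly along such a projective family.
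\end{rem}

\begin{rem}
Our results are inequalities, and we prove no converse. They do not exclude singular spectrum. On $\Z^d$ with $d\ge3$ the method does not reach the energies in $(4,4d-4)$, because there the set of most slowly decaying channels changes with the energy.
\end{rem}

\section{Proofs}\label{sproofs}
We use the extended maximum principle \cite[Theorem 3.6.9]{Ra} in the following form. Let $u$ be subharmonic and bounded above on a triangle or a half-plane, with $\limsup u\le0$ at all but countably many boundary points. Then $u\le0$.

\subsection{Proof of Lemma \ref{lrate}}
1. After conjugation we may assume that all reference densities are the identity. It is enough to bound $\I_{J'}(\nu\,|\,\nu^0)$ for intervals $J'\Subset J$ whose endpoints are not atoms of $\nu$. We have
\[\I_{J'}(\nu\,|\,\nu^0)=\tr\big(\nu(J')-|J'|I\big)-\int_{J'}\log\det\nu' ,\]
and $\nu_n(J')\to\nu(J')$. Divide $J'$ into intervals $J_i$ whose endpoints are not atoms. By concavity, for $\varepsilon>0$,
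\[\limsup_n\int_{J'}\log\det\nu_n'\le\sum_i|J_i|\log\det\Big(\varepsilon+\frac{\nu(J_i)}{|J_i|}\Big).\]
As the mesh tends to $0$, the step functions $\nu(J_i)/|J_i|$ stay bounded in $L^1$ and tend to $\nu'$ almost everywhere. By uniform integrability, the right side tends to $\int_{J'}\log\det(\varepsilon+\nu')$. Now let $\varepsilon\downarrow0$.

2. Each $U_j(E)$ is an isometry, and the normalized measure associated with $\Phi_j^*\nu\Phi_j$ is $U_j^*(X\,dE+d\tilde\nu_s)U_j$. Jensen's inequality in an eigenbasis of $U_j^*XU_j$ gives
\begin{equation}\label{jensen}
\tr\eta(U_j^*XU_j)\le\tr U_j^*\eta(X)U_j .
\end{equation}
Sum over $j$, and use $\eta(X)\ge0$ and $\tilde\nu_s\ge0$.\QED

\subsection{Proof of Lemma \ref{lkop}}
Set $\xi(t)=\tr(t-\Gamma-D)_+-\tr(t-\Gamma)_++\tr\Pi_tD$. Since $\tr Q=\tr\Pi_t$,
\[\tr[(\Pi_t-Q)(\Gamma+D)]=\tr Q(t-\Gamma-D)-\tr\Pi_t(t-\Gamma)+\tr\Pi_tD\le\xi(t).\]
The choice $Q=\Pi_t$ shows that $\xi\ge0$. For all large $T$,
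\[\int_{-T}^T\xi=\tfrac12\tr(T-\Gamma-D)^2-\tfrac12\tr(T-\Gamma)^2+\tr(T-\Gamma)D=\tfrac12\tr D^2 .\]\QED

\subsection{Proof of Lemma \ref{ltri}}
Take an isosceles triangle with base $[b,b']$, height less than $1$, and base angles at most $\pi/2k$. The function
\[g(z)=-\Im(z-b)^{-k}+\Im(b'-z)^{-k}\]
is harmonic in the triangle, where both of its terms are positive. On the two slanted sides, $g\ge c(\Im z)^{-k}$. The extended maximum principle gives $u\le Mg/c$ in the triangle. Above the middle half of the base, $g$ is bounded inside the triangle and $\Im z$ is bounded below outside it.\QED

\subsection{Proof of Lemma \ref{lpot}}
After an affine change of variable, $\mathbb D$ is the unit disc. The map $\zeta=\sqrt z+1/\sqrt z$, with $\Im\sqrt z>0$, sends $\Omega$ conformally onto the upper half-plane, and $|\zeta|^2\sim|z|$ at infinity. In this variable the boundary values of $u$ are at most $C_0M/(1+s^2)$, $s\in\R$. Hence
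\[U(\zeta)=C_0M\,\Im\frac{-1}{\zeta+i}-u(z(\zeta))\]
is a nonnegative superharmonic function. It therefore dominates its Poisson integrals:
\[U(i\varepsilon+it)\ge\frac1\pi\int_\R\frac{t\,U(s+i\varepsilon)}{s^2+t^2}\,ds .\]
Multiply by $t$ and let $t\to\infty$. Since $u=O(|\zeta|^{-2})$, monotone convergence gives $\int_\R U(s+i\varepsilon)\,ds\le\pi C_0M$. The map $\zeta$ extends analytically across $\bar J$ from above, with positive derivative. Thus $z_\varepsilon(E)=z(\zeta(E)+i\varepsilon)$ is an approach to $J$. The claim follows from $-u\le U$ and $U\geq0$.\QED

\subsection{Proof of Theorem \ref{tcont}}\label{scont}
Let $\E$ denote the integral in (\ref{main}). The spectral measure of the potential $V1_{[-L,L]}$ tends vaguely to $\mu$ as $L\to\infty$, by the Neumann series at $z<-v_0$. By Lemma \ref{lrate}, we may thus assume that $V$ vanishes outside $[-L,L]$, provided our constant does not depend on $L$.

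Let $G(x,x')$ be the kernel of $R=(H-z)^{-1}$, and set
\[T^\pm=e^{\kappa L}G(\pm L,0)\,\omega,\qquad Z=G(0,0)\,\omega-I .\]
Fix $\delta>0$ and $E_1$ with $\Lambda+\delta<E_1<\inf J$. Define
\begin{equation}\label{defu}
u_\lambda=\sum_\pm\log|\det P_\lambda T^\pm P_\lambda|-\Re\tr P_\lambda Z+\Re\int\tr\big[P_\lambda\omega^{-1}V(s)\big]ds
\end{equation}
and
\[u=\frac1\delta\int_\Lambda^{\Lambda+\delta}u_\lambda\,d\lambda .\]
Each $u_\lambda$ is subharmonic on $\C\setminus\Sigma$, and $u$ is a finite convex combination of these functions. We write $P$ for $P_\lambda$. In Steps 1 and 2 the implicit constants may depend on $p,B,V,L$. In Steps 3 and 4 the constants $C,c,k$ do not.

\medskip\noindent\textbf{Step 1: behaviour at infinity.}
As $|z|\to\infty$ in $\C\setminus\Sigma$, we have $\kappa=\sqrt{-z}+O(|z|^{-1/2})$. So on $[-L,L]^2$ the free kernel is $O(|z|^{-1/2}e^{-|x-x'|\Re\sqrt{-z}})$, while $\|e^{\kappa L}\|=O(e^{L\Re\sqrt{-z}})$. The Born series converges and gives
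\begin{align*}
T^\pm&=I-\int\omega^{-1}e^{\pm\kappa s}V(s)e^{-\kappa|s|}\,ds+O(1/|z|),\\
Z&=-\int\omega^{-1}e^{-\kappa|s|}V(s)e^{-\kappa|s|}\,ds+O(1/|z|),
\end{align*}
where the integrals are $O(|z|^{-1/2})$. Thus $\log|\det PT^\pm P|=\Re\tr P(T^\pm-I)+O(1/|z|)$. Since
\[e^{\kappa(s-|s|)}+e^{\kappa(-s-|s|)}=1+e^{-2\kappa|s|},\]
the terms linear in $V$ cancel in (\ref{defu}), and
\begin{equation}\label{infty}
|u(z)|=O(1/|z|).
\end{equation}

\medskip\noindent\textbf{Step 2: behaviour near the real axis.}
Let $\Im z\neq0$ and let $\epsilon$ be its sign. For $x\ge L$ we have $G(\pm x,0)=e^{-\kappa(x-L)}G(\pm L,0)$. By the resolvent identity,
\begin{equation}\label{flux}
\epsilon\Im G(0,0)=|\Im z|\int G(x,0)^*G(x,0)\,dx\ge\sum_\pm G(\pm L,0)^*K\,G(\pm L,0),
\end{equation}
where $K=|\Im z|(2\gamma)^{-1}=|\Im\kappa|$. Put
\[X_\lambda(z)=2\epsilon K^{1/2}P\,\Im G(0,0)\,PK^{1/2},\qquad N_\pm=2K^{1/2}PG(\pm L,0)PK^{1/2}.\]
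Since $K\ge PKP$, (\ref{flux}) gives $X_\lambda\ge\frac12(N_+^*N_++N_-^*N_-)$. By concavity,
\[\sum_\pm\log|\det N_\pm|\le\log\det X_\lambda .\]

Now let $z$ be near a compact subset of $(\Lambda+\delta,\infty)$. On $\ran P$, the matrix $K$ is bounded above and below, and
\begin{equation}\label{open}
\gamma=O(|\Im z|),\qquad\omega=-2i\epsilon K+O(|\Im z|).
\end{equation}
Hence $\log|\det PT^\pm P|=\log|\det N_\pm|+O(|\Im z|)$, and the last term of (\ref{defu}) is $O(|\Im z|)$. Moreover $\Re\tr PZ=\tr(X_\lambda-P)+O(r(z))$, where
\[r(z)=|\Im z|\big(1+\|G(0,0)\|\big).\]
So $u_\lambda\le-\tr\eta(X_\lambda)+O(r)$. As $X_\Lambda$ is a compression of $X_\lambda$, (\ref{jensen}) yields
\begin{equation}\label{bdry}
u(z)\le-\tr\eta(X_\Lambda(z))+O(r(z)).
\end{equation}
By (\ref{mu}) and dominated convergence, $r$ is locally bounded, and $r(z)\to0$ as $z$ tends to any real point that is not an atom of $\mu$. Thus $u$ is locally bounded above near $(\Lambda+\delta,\infty)$, and $\limsup u\le0$ at all but countably many points of this half-line.

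\medskip\noindent\textbf{Step 3: the uniform upper bound.}
Fix $r_0\geq1$. For $z\notin\Sigma$ let $\rho=\min(1,\operatorname{dist}(z,\Sigma))$. We shall prove
\begin{equation}\label{upper}
u(z)\le C\rho^{-k}\E\qquad(|z|\le r_0),
\end{equation}
with $C,k$ depending only on $\Lambda,\delta,v_0,\sigma,r_0$. We write $O_\rho(\E)$ for any quantity whose modulus has such a bound.

Write $\gamma=\gamma(B)$ with $\gamma(b)=\Re\sqrt{b-z}$. For $b\ge0$,
\begin{equation}\label{gamma}
\gamma(b)\ge c\rho,\qquad\gamma'(b)=\frac{\gamma(b)}{2|b-z|},\qquad\gamma(b)^2\ge b-r_0 .
\end{equation}
In particular $\gamma$ is strictly increasing, and $\gamma'\ge c\rho$ on $[\Lambda,\Lambda+\delta]$.

\smallskip\emph{A first order equation.}
For $x\ge0$, let $R_x$ be the resolvent of $H$ on $(x,\infty)$ with a Dirichlet condition, so that $\|R_x\|\le1/\rho$. Define $\Theta_x:\C^p\to L^2((x,\infty),\C^p)$ and its transpose by
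\[(\Theta_x\phi)(s)=e^{-\kappa(s-x)}\phi,\qquad\Theta_x^tg=\int_x^\infty e^{-\kappa(s-x)}g(s)\,ds .\]
A square integrable solution of $-\psi''+\kappa^2\psi=-V\psi$ on $(x,\infty)$ equals $(1-R_xV)\Theta_x\psi(x)$. Applying $\Theta_x^t$ to the equation and integrating by parts gives $\psi'(x)+\kappa\psi(x)=-\Theta_x^tV\psi$. Consequently, for $x>0$,
\begin{equation}\label{ode}
\partial_xG(x,0)=-(\kappa+A(x))\,G(x,0),\qquad A(x)=\Theta_x^t(V-VR_xV)\Theta_x .
\end{equation}
Let $\Theta,\Theta^t$ be defined in the same way on the whole line, with kernel $e^{-\kappa|s|}$. The resolvent identity gives
\begin{equation}\label{Z}
Z=-\omega^{-1}\Theta^t(V-VRV)\Theta .
\end{equation}

\smallskip\emph{Evolution of volumes.}
Let $Y(x)$ be the restriction of $G(x,0)\omega$ to $\ran P$. It is injective, because $G(0,0)$ is invertible by (\ref{mu}) and $Y$ solves (\ref{ode}). Let $Q_\lambda(x)$ be the projection on its range. Then
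\[\partial_x\,\tfrac12\log\det Y^*Y=-\tr Q_\lambda(\gamma+\Re A).\]
At the two ends of $[0,L]$ we have
\begin{align*}
\log|\det PT^+P|&\le L\tr P\gamma+\tfrac12\log\det Y(L)^*Y(L),\\
\tfrac12\log\det Y(0)^*Y(0)&\le\tfrac12\tr\big(Y(0)^*Y(0)-P\big)=\Re\tr PZ+\tfrac12\|ZP\|_2^2 .
\end{align*}
Therefore
\begin{equation}\label{vol}
\begin{aligned}
\log|\det PT^+P|\le{}&\Re\tr PZ+\tfrac12\|ZP\|_2^2-\int_0^L\tr P\Re A\,dx\\
&+\int_0^L\tr\big[(P_\lambda-Q_\lambda)(\gamma+\Re A)\big]dx .
\end{aligned}
\end{equation}

\smallskip\emph{The high channels.}
Let $\Lambda'=C_1/\rho$, $\Pi=P_{\Lambda'}$ and $\Pi^\perp=I-\Pi$. By (\ref{ode}),
\[\|\Pi^\perp A\Pi^\perp\|\le\frac{v_0+v_0^2/\rho}{2\gamma(\Lambda')}.\]
By (\ref{gamma}), we can fix $C_1$ so large that this is at most $\gamma(\Lambda')/2$ and that $\gamma(\Lambda')/2>\gamma(\Lambda+\delta)$. Decompose $\gamma+\Re A(x)=\Gamma(x)+D(x)$, where
\[\Gamma=\gamma+\Pi^\perp(\Re A)\Pi^\perp,\qquad D=\Re(A\Pi+\Pi A\Pi^\perp).\]
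The matrix $\Gamma$ commutes with $\Pi$. It equals $\gamma(B)$ on $\ran\Pi$ and exceeds $\gamma(\Lambda+\delta)$ on $\ran\Pi^\perp$. Hence
\begin{equation}\label{order}
1_{(-\infty,\gamma(\lambda)]}(\Gamma)=P_\lambda\qquad(\Lambda\le\lambda\le\Lambda+\delta).
\end{equation}

\smallskip\emph{Quadratic terms.}
We have $\int\|V(s)\Pi\|_2^2\,ds\le(1+\Lambda')^\sigma\E=O_\rho(\E)$. Both $\|V\Theta_x\Pi\|_2^2$ and $\|\Pi\Theta_x^tV\|_2^2$ are at most
\[w(x)=\int_x^\infty e^{-2c\rho(s-x)}\|V(s)\Pi\|_2^2\,ds,\qquad\text{and}\qquad\int_0^Lw=O_\rho(\E).\]
The operator norms of $\Theta_x,\Theta_x^t,\Theta,\Theta^t,R_x,R$ and $\omega^{-1}$ are at most $C/\rho$. So (\ref{ode}) gives $\|A\Pi\|_2^2+\|\Pi A\|_2^2\le C\rho^{-4}w(x)$, and hence $\int_0^L\|D\|_2^2\,dx=O_\rho(\E)$. Also, since $P\le\Pi$,
\[|\tr P\Theta_x^tVR_xV\Theta_x|\le w(x)/\rho .\]
Integrating the linear part of $A$ explicitly, and treating (\ref{Z}) in the same way, we obtain $\|ZP\|_2^2=O_\rho(\E)$ and
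\begin{equation}\label{linear}
\begin{aligned}
\int_0^L\tr PA\,dx&=\int_0^L\tr\big[P\omega^{-1}(1-e^{-2\kappa s})V(s)\big]ds+O_\rho(\E),\\
\tr PZ&=-\int\tr\big[P\omega^{-1}e^{-2\kappa|s|}V(s)\big]ds+O_\rho(\E).
\end{aligned}
\end{equation}

\smallskip\emph{Averaging over $\lambda$.}
For each $x$, apply Lemma \ref{lkop} at $t=\gamma(\lambda)$, as (\ref{order}) allows. This gives
\begin{equation}\label{average}
\frac1\delta\int_\Lambda^{\Lambda+\delta}\tr\big[(P_\lambda-Q_\lambda)(\Gamma+D)\big]d\lambda\le\frac{\|D\|_2^2}{2\delta\min_{[\Lambda,\Lambda+\delta]}\gamma'} .
\end{equation}
Thus the average of the last term in (\ref{vol}) is at most $O_\rho(\E)$.

The same estimates hold for $T^-$, by reflection. Insert the two inequalities (\ref{vol}) in (\ref{defu}) and use (\ref{linear}). The terms linear in $V$ add up to
\[\Re\int\tr\Big[P\omega^{-1}\big(-e^{-2\kappa|s|}-(1-e^{-2\kappa|s|})+1\big)V(s)\Big]ds=0 .\]
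This proves (\ref{upper}).

\medskip\noindent\textbf{Step 4: conclusion.}
Let $\mathbb D$ be the closed disc with diameter $[-v_0-1,E_1]$. By (\ref{upper}) and Step 2, Lemma \ref{ltri} applies above and below a small interval centred at $E_1$. Using (\ref{upper}) on the rest of the circle, we get $u\le C\E$ on $\partial\mathbb D\setminus\{E_1\}$. By (\ref{infty}) and Step 2, Lemma \ref{lpot} now applies with $M=C\E$. Together with (\ref{bdry}) and dominated convergence, it gives an approach to $J$ such that
\[\limsup_{\varepsilon\downarrow0}\int_J\tr\eta\big(X_\Lambda(z_\varepsilon(E))\big)\,dE\le C\E .\]
For $\chi\in C_c(J)$, the function
\[E'\mapsto\frac1\pi\int\chi(E)\Im\frac1{E'-z_\varepsilon(E)}\,dE\]
tends pointwise to $\chi$ and is dominated by a multiple of $(1+E'^2)^{-1}$. On $F$, the matrix $2\pi K(z_\varepsilon(E))$ tends uniformly to $W_0(E)^{-1}$, where $W_0$ is the density of $\mu_F^0$. Hence $X_\Lambda(z_\varepsilon(E))\,dE$ tends vaguely to $W_0^{-1/2}d\mu_FW_0^{-1/2}$. The first part of Lemma \ref{lrate} gives (\ref{main}).\QED

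\subsection{Proof of Theorem \ref{tdisc}}
Each $E\in\bar J$ lies in an interval $(\Lambda_1,2+\Lambda_1/2)$ with $\Lambda<\Lambda_1<E$. By compactness and Lemma \ref{lrate}, we may assume that $\bar J\subset(\Lambda,2+\Lambda/2)$. Fix $\delta>0$, $E_1$ and $E_2$ with
\[\Lambda+\delta<E_1<\inf J,\qquad\sup J<E_2<2+\Lambda/2 .\]
Let $\E=\sum\tr V(x)^2$. As in Section \ref{scont}, we take $V$ supported in $[-L,L]$, with $L\geq1$, and define $u$ through (\ref{defu}). We follow the same four steps.

\medskip\noindent\textbf{Step 1.}
Now $e^{-\kappa}$ and $\omega^{-1}$ are both $-1/z+O(|z|^{-2})$. The Born expansions hold with sums of size $O(1/|z|)$ and remainders $O(|z|^{-2})$. The same cancellation gives $|u|=O(|z|^{-2})$.

\medskip\noindent\textbf{Step 2.}
Inequality (\ref{flux}) holds with $K=|\Im z|(1-e^{-2\gamma})^{-1}=|\Im e^\kappa|$. On $\ran P$, the function $e^{-\kappa}$ extends analytically across $(\Lambda+\delta,4)$ from either side, with non-real values of modulus one. So (\ref{open}), (\ref{bdry}) and their consequences hold near this interval.

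\medskip\noindent\textbf{Step 3.}
Let $z\notin\Sigma$ with $\Re z<2+\Lambda/2$. The number $\gamma(b)$ depends only on $|2+b-\Re z|$ and $\Im z$. From $2\cosh\kappa=2+b-z$ we get
\[2(e^{\gamma(b)}-1)\ge\rho,\qquad\gamma'(b)=\Re\frac1{\omega(b)}=\frac{(2+b-\Re z)\tanh\gamma(b)}{|\omega(b)|^2}.\]
For $\lambda\ge\Lambda$ we have $2+\lambda-\Re z>\Lambda/2>\Re z-2$. So, for $b\ge0$, the inequality $\gamma(b)\le\gamma(\lambda)$ holds exactly when $b\le\lambda$. This is (\ref{order}) with $\Gamma=\gamma(B)$. Moreover $\gamma'\ge c\rho(1+|z|)^{-2}$ on $[\Lambda,\Lambda+\delta]$. No cutoff is needed here, and we take $\Pi=I$.

Let $R_x$ be the resolvent of $H$ restricted to $\{s>x\}$, and let $(\Theta_x\phi)(s)=e^{-\kappa(s-x-1)}\phi$. Define $A(x)$ as in (\ref{ode}). Formula (\ref{Z}) is unchanged. For $x\ge0$,
\[G(x+1,0)=S(x)G(x,0),\qquad S(x)=R_x(x+1,x+1)=e^{-\kappa}\big(I-A(x)e^{-\kappa}\big).\]
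Since $S(x)^{-1}=2+B+V(x+1)-z-S(x+1)$, both $S^*S$ and $e^{-2\gamma}$ are at least $a:=c\rho^2(1+|z|)^{-2}$.

Define $D(x)$ by $\gamma+D=-\frac12\log S^*S$. The map $S$ multiplies $\ell$-dimensional volumes by at most the product of its $\ell$ largest singular values. Hence (\ref{vol}) holds with sums over $0\le x<L$ and with $D$ in place of $\Re A$. Here $Q_\lambda$ projects on $\tr P_\lambda$ lowest eigenvectors of $\gamma+D$. Inequality (\ref{average}) holds as before. To estimate $D$, put
\[N=S^*S-e^{-2\gamma}=-2\Re\big(e^{-2\gamma}Ae^{-\kappa}\big)+(Ae^{-\kappa})^*e^{-2\gamma}Ae^{-\kappa}.\]
Then $-2D=\int_0^\infty(e^{-2\gamma}+t)^{-1}N(S^*S+t)^{-1}dt$. One more use of the resolvent identity gives
\begin{equation}\label{log}
\|D\|_2\le\frac{\|N\|_2}{a},\qquad
\big|\tr PD-\Re\tr PAe^{-\kappa}\big|\le\frac{\|e^{-\kappa}\|^4\|A\|_2^2}{a}+\frac{\|N\|_2^2}{a^2}.
\end{equation}
Finally, $\sum_{x=0}^{s-1}e^{-\kappa}e^{-2\kappa(s-x-1)}=\omega^{-1}(1-e^{-2\kappa s})$. So (\ref{linear}) holds with $Ae^{-\kappa}$ in place of $A$. The linear terms cancel as before, and we obtain (\ref{upper}) for $\Re z<2+\Lambda/2$.

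We also need the following bound, in which $C$ and the meaning of ``large'' do not depend on $p,B,V,L$:
\begin{equation}\label{line}
u(z)\le C\E|z|^{-2}\qquad(\Re z=E_2,\ |z|\text{ large}).
\end{equation}
For such $z$, the operators $\Theta_x,\Theta$, their transposes and $A$ have norm at most $C$. The operators $R_x,R,\omega^{-1},e^{-\kappa}$ have norm at most $C/|z|$. So $\|Z\|_2^2$ and the errors in (\ref{linear}) are at most $C\E|z|^{-2}$.

Write $O_2(t)$ for a sequence of matrices whose squared Hilbert--Schmidt norms have sum at most $Ct^2\E$. Then $A(x)=V(x+1)+O_2(1/|z|)$, and therefore
\[e^{-2\gamma}A(x)e^{-\kappa}=-|z|^{-2}z^{-1}V(x+1)+O_2(|z|^{-4}).\]
Since $V$ is Hermitian and $\Re(1/z)=E_2|z|^{-2}$, this gives $N=O_2(|z|^{-4})$. By (\ref{log}), $D=O_2(|z|^{-2})$, and the errors in $\tr PD$ sum to at most $C\E|z|^{-2}$. The right sides of (\ref{average}) sum to at most $C|z|^2\cdot\E|z|^{-4}$. This proves (\ref{line}).

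\medskip\noindent\textbf{Step 4.}
By Lemma \ref{ltri}, $u\le C\E$ near $E_1$ and near $E_2$. The map $z'=-(E_2-z)^2$ sends $\{\Re z<E_2\}$ conformally onto $\C\setminus[0,\infty)$ and is increasing on $(-\infty,E_2)$. In the variable $z'$, let $\mathbb D$ be the disc whose diameter joins the images of $-v_0-1$ and $E_1$. The slit to its right is the image of $[E_1,E_2]$ together with the line $\Re z=E_2$.

By Steps 1 and 2, (\ref{upper}) and (\ref{line}), the hypotheses of Lemma \ref{lpot} hold in this variable with $M=C\E$. Pulling back gives an approach to $J$ such that $-\int_Ju(z_\varepsilon(E))\,dE\le C\E$. The argument at the end of Section \ref{scont} now applies without change.\QED

\subsection{Proof of Theorem \ref{trandom}}
We may assume that $\E(V)<\infty$. Let $n$ be a large multiple of $4$. For $j\in\Z^m$, let $V^{n,j}$ be the potential that equals $V$ on $[-n,n]\times([0,n)^m-j)$, vanishes for $|x|>n$, and is $n\Z^m$-periodic in $y$.

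In the continuous case, let $\mathfrak H_n\subset L^2(\R^m/n\Z^m)$ be spanned by the Fourier modes with $|k|^2\le n$. In the discrete case, let $\mathfrak H_n=\ell^2(\Z^m/n\Z^m)$. Let $B_n$ be the operator $-\Delta_y$ on $\mathfrak H_n$ and let $F_n=\ran 1_{[0,\Lambda]}(B_n)$. Compress $V^{n,j}(x,\cdot)$ to $\mathfrak H_n$, and denote by $\nu^{n,j}$ the resulting spectral measure, compressed to $F_n$. Denote by $\nu^n_0$ the same measure for $V=0$.

In the continuous case, take $\sigma=m$. For the compression of $V^{n,0}$, the trace in (\ref{main}) is at most
\[n^{-m}\sum_{k\in(2\pi/n)\Z^m}(1+|k|^2)^{-m}\int_{[0,n)^m}V(x,y)^2\,dy\le C\int_{[0,n)^m}V(x,y)^2\,dy .\]
So in either case Theorem \ref{tcont} or \ref{tdisc} gives
\begin{equation}\label{torus}
\mathbb E\,\I_J(\nu^{n,0}\,|\,\nu^n_0)\le Cn^m\E(V).
\end{equation}

\medskip\noindent\textbf{Averaging over translations.}
The elements of $F$ decay rapidly. The periodization $\Phi\phi=\sum_l\tau_{nl}\phi$ maps $F$ into $F_n$, by the Poisson formula. Let $\Phi_j=\tau_j\Phi$ for $j\in\{0,\dots,n-1\}^m$. Then
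\[\Phi_j^*\Phi_{j'}=\sum_{l\in\Z^m}P_F\tau_{j'-j+nl}P_F .\]
In particular $\Phi_j^*\Phi_j\ge\frac12$ for large $n$. This Gram matrix is block circulant, and the discrete Fourier transform shows that its norm is at most $\beta(F)$. Hence $\|\sum_j\Phi_j\Phi_j^*\|\le\beta(F)$.

On $J$, the density of $\nu_0^n$ lies between two positive constants that depend only on $\Lambda$ and $J$. So the second part of Lemma \ref{lrate} applies with $\|\sum_jU_jU_j^*\|\le C\beta(F)$. By stationarity, $\Phi_j^*\nu^{n,0}\Phi_j$ has the law of $\Phi^*\nu^{n,j}\Phi$. Thus (\ref{torus}) gives
\[\sum_j\mathbb E\,\I_J(\Phi^*\nu^{n,j}\Phi\,|\,\Phi^*\nu^n_0\Phi)\le C\beta(F)n^m\E(V).\]
Among the $(n/2)^m$ indices in $[n/4,3n/4)^m$ there is a deterministic $j_n$ with
\begin{equation}\label{good}
\mathbb E\,\I_J(\Phi^*\nu^{n,j_n}\Phi\,|\,\Phi^*\nu^n_0\Phi)\le2^mC\beta(F)\E(V).
\end{equation}

\medskip\noindent\textbf{Passage to the limit.}
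Fix a realization of $V$ and write $V_n=V^{n,j_n}$. Then $V_n=V$ on $[-n/4,n/4]^d$. We claim that $\Phi^*\nu^{n,j_n}\Phi\to\mu_F$ vaguely.

Take $z=-t$ with $t>v_0$, and $\phi,\psi\in F$. Expand the transform (\ref{mu}) of $\langle\Phi\phi,\nu^{n,j_n}\Phi\psi\rangle$ in its Neumann series. The term of order $\ell$ is $O((v_0/t)^\ell)$ uniformly in $n$, so it suffices to treat each term. In the continuous case, removing the projections on $\mathfrak H_n$ changes this term by $O(1/n)$, because the free resolvent has norm at most $1/n$ on the discarded modes. After lifting periodic functions to the whole space, the term becomes
\[(-1)^\ell\int\overline{\phi(y)}\,\big[(R^0V_n)^\ell R^0(\delta_0\otimes\Phi\psi)\big](0,y)\,dy,\qquad R^0=(-\Delta+t)^{-1}.\]
The operator $R^0$ is convolution with a nonnegative integrable kernel, whose integral in $y$ is bounded uniformly in $x$. Moreover $V_n\to V$ and $\Phi\psi\to\psi$ boundedly and pointwise. By dominated convergence, the term tends to the corresponding term for $H$. This proves the claim.

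The density of $\Phi^*\nu_0^n\Phi$ is a Riemann sum in the Fourier variable, and it converges uniformly on $J$ to the density of $\mu^0_F$. Now (\ref{mainrandom}) follows from (\ref{good}), the first part of Lemma \ref{lrate} and Fatou's lemma.\QED

\subsection{Proof of Corollary \ref{cac}}
Let $J$ have rational endpoints, with $\bar J\subset(0,\infty)$ in the continuous case and $\bar J\subset(0,4)$ in the discrete case. Take $0<\Lambda<\inf J$. Since $m\ge1$, there is an admissible subspace $F$ of any given dimension $\ell$. By Theorem \ref{trandom}, almost surely $\I_J(\mu_F\,|\,\mu_F^0)<\infty$. Then $\mu_F'$ has rank $\ell$ almost everywhere on $J$. By Section \ref{sspec}, the a.c.\ multiplicity of $H$ is at least $\ell$ there. It remains to intersect these events over the countably many pairs $(J,\ell)$.

On $\Z^d$, multiplication by $(-1)^{x+y_1+\dots+y_m}$ conjugates $-\Delta+V$ to $4d-(-\Delta-V)$. Applying the result to $-V$ gives the interval $(4d-4,4d)$.\QED

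\end{document}
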